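\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fh}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}

\title{Hypertranscendence of Mahler functions in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
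We consider linear difference equations of any order over $\C(z_1,\dots,z_n)$, for the Mahler operator attached to a nonsingular matrix $T$ with nonnegative integer entries. Suppose that no variable is periodic under this operator. We prove that every power series solution is either rational or hypertranscendental with respect to one of the variables. We also prove that no irrational solution satisfies an algebraic partial differential equation if and only if the characteristic polynomial of $T$ is irreducible with multiplicatively independent roots. The proofs rest on showing that a system which is integrable along a single eigendirection of $T$ is equivalent to one whose coefficients are constant in that direction.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{AS17}, Arreche and Singer gave a method for showing that the differential Galois group of a linear difference system over $\C(x)$, in the sense of \cite{HS08}, is large. By a theorem of Cassidy \cite{Cas89}, the semisimple part of this group can be small only if some associated system is \emph{integrable}, that is, compatible with a linear differential system. By a theorem of Sch\"afke and Singer \cite{SS19}, an integrable system is equivalent to one with constant coefficients, and so has an abelian Galois group. Adamczewski, Dreyfus, and Hardouin \cite{ADH21} combined this method with an induction on the order. They proved that a power series in one variable satisfying a linear Mahler equation is either rational or hypertranscendental, which completed earlier results of \cite{Bez94} and \cite{DHR18}.

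Mahler's theory has concerned functions of several variables from the start. Let $T=(t_{ij})$ be a nonsingular $n\times n$ matrix with nonnegative integer entries, let $z=(z_1,\dots,z_n)$, and let $\sigma$ be the substitution $z_i\mapsto\prod_jz_j^{t_{ij}}$. A series $f\in\C[[z]]$ is a \emph{$T$-Mahler function} if
\begin{equation}\label{mahler}
a_0f+a_1\sigma(f)+\dots+a_r\sigma^r(f)=0
\end{equation}
for some $a_i\in\C[z]$, not all zero. Hypertranscendence for (possibly inhomogeneous) equations of order one was studied by Mahler \cite{Mah30}, Kubota \cite{Kub77}, and Loxton and van der Poorten \cite{LvdP77}. For general order, the best result we know is the recent theorem of Brechler \cite[Thm.~1.6]{Bre26}: if no variable $z_i$ is $\sigma$-periodic, then a $T$-Mahler function with algebraic coefficients is rational or transcendental. Hypertranscendence is one of the properties listed in \cite{Bre26} as known in one variable, and it has remained open in several.

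In this paper we settle this question. We show that if no variable is periodic, then \emph{a $T$-Mahler function that satisfies an algebraic differential equation with respect to each variable is rational} (Theorem~\ref{dichotomy}). The hypothesis on $T$ is necessary. This follows from a description of the Mahler functions that satisfy an algebraic differential equation along a given vector field $\sum v_iz_i\,\partial/\partial z_i$ (Theorem~\ref{direction}). One can also ask for the stronger conclusion that all the partial derivatives of $f$ are algebraically independent. We show that \emph{this holds for every irrational $T$-Mahler function if and only if the characteristic polynomial of $T$ is irreducible over $\Q$ and its roots are multiplicatively independent} (Theorem~\ref{pde}). Through the lifting theorem of \cite{AF} and \cite{Bre26}, these results give the algebraic independence of values of derivatives (Corollary~\ref{values}).

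We follow the idea of \cite{AS17} of reducing integrable systems to constant ones, but the theorem of \cite{SS19} is no longer available. The derivations that are compatible with $\sigma$ come from the eigenvectors of $T$. Their integral curves are usually Zariski-dense in a torus of dimension greater than one, so we cannot restrict to an algebraic curve and use monodromy. We give an algebraic argument that works over an arbitrary difference field of coefficients. This generality lets us enlarge the coefficient field repeatedly, which takes the place of the induction in \cite{ADH21}.

The paper is organized as follows. In Section~\ref{constant-sec} we recall some Galois theory and introduce our base fields. In Section~\ref{int-sec} we prove that integrable systems are constant, and in Section~\ref{alg-sec} we extend this to systems with differentially algebraic solutions. In Section~\ref{hyper-sec} we apply these results to ordinary differential equations satisfied by Mahler functions, and in Section~\ref{pde-sec} to partial differential equations.

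\section{Constant systems}\label{constant-sec}

All fields have characteristic zero, and a $\sigma$-field is a field with an automorphism $\sigma$. A \emph{$\sigma$-module} over a $\sigma$-field $K$ is a finite-dimensional vector space $M$ with a semilinear bijection $\sigma$. If the entries of a column $e$ form a basis and $\sigma(e)=Ae$, we call $\sigma(Y)=AY$ a \emph{system} of $M$. The module is \emph{trivial} if we can take $A=I$. A $\sigma$-module is also a $\sigma^N$-module for each $N\geq1$, and we will often replace $\sigma$ by a power.

Suppose that $C=K^\sigma$ is algebraically closed. We use the following facts from \cite[Ch.~1]{PuSi}.
\begin{itemize}
\item[(G1)] The system has a Picard-Vessiot ring $S=K[Z,\frac1{\det Z}]$, where $Z$ is a fundamental matrix. It is reduced and $\sigma$-simple, $S^\sigma=C$, and it is the coordinate ring of a torsor under the Galois group $G$. The representations of $G$ correspond to the modules obtained from $M$ by constructions of linear algebra. These include all $\sigma$-modules contained in $S$.
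\item[(G2)] The ring $S$ is a finite product of domains. For some $N$, the fraction field of each factor is a $\sigma^N$-field with constants $C$ over which $M$ becomes trivial.
\item[(G3)] Let $K'$ be a $\sigma^N$-field extension of $K$ with constants $C$. The Galois group of $K'\otimes M$ is a closed subgroup of $G$, compatibly with constructions of linear algebra. It has finite index if $K'=K$.
\item[(G4)] If $Z$ is a fundamental matrix for $\sigma^N$ in any $\sigma^N$-field extension of $K$, then $\dim G\leq\operatorname{trdeg}K(Z)/K$. This holds because the Picard-Vessiot ring for $\sigma^N$ is a quotient of $K[Z,\frac1{\det Z}]$.
\end{itemize}

For a field $k$ and a finite-dimensional $\Q$-vector space $\Xi$, let $k[z^\Xi]$ be the group algebra of $\Xi$ and $k(z^\Xi)$ its fraction field. The ring $k[z^\Xi]$ is a union of Laurent polynomial rings, and its units are the monomials $cz^m$ with $c\in k^\times$. Coprime Laurent polynomials remain coprime when we enlarge $k$ or the lattice of exponents. Hence every element of $k(z^\Xi)$ can be written in lowest terms.

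\begin{lem}\label{support}
Let $k$ be a $\sigma$-field and $m\mapsto mT$ an automorphism of $\Xi$, and let $\Xi_{\rm per}$ be the subspace of periodic vectors. Suppose that $\sigma$ is extended to $k(z^\Xi)$ so that $\sigma(z^m)\in k^\times z^{mT}$.
\begin{enumerate}
\item If $0\neq P\in k[z^\Xi]$ and $\sigma(P)/P$ is a monomial, then the difference of any two exponents of $P$ lies in $\Xi_{\rm per}$.
\item Every $\sigma$-periodic element of $k(z^\Xi)$ lies in $k(z^{\Xi_{\rm per}})$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $T$ maps the support of $P$ onto a translate of itself, so it permutes the finite set of differences. In (2), let $P/Q$ be in lowest terms, nonzero, and fixed by $\sigma^N$. Then $\sigma^N$ multiplies $P$ and $Q$ by the same monomial, and the same argument applies to the union of their supports.
\end{proof}

Until the end of Section~\ref{alg-sec} we work in the following setting. Let $k$ be a $\sigma$-field, and let $\lambda\in k^\sigma$ be a nonzero algebraic integer that is not a root of unity. Let $\Lambda\subset k^\sigma$ be a finite-dimensional $\Q$-subspace with $\lambda\Lambda=\Lambda$, and let $a\mapsto c_a$ be a homomorphism $\Lambda\to k^\times$. We extend $\sigma$ to $K$ and define a $k$-linear derivation $\theta$ by
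\begin{equation}\label{setting}
K=k(t^\Lambda),\qquad \sigma(t^a)=c_at^{\lambda a},\qquad\theta(t^a)=at^a.
\end{equation}
Then $\theta\sigma=\lambda\sigma\theta$, and $K^\sigma=k^\sigma$ by Lemma~\ref{support}. The setting is preserved if we replace $(\sigma,\lambda)$ by $(\sigma^N,\lambda^N)$, or $k$ by a $\sigma$-field extension.

\begin{defn}
Let $M$ be a $\sigma$-module over $K$ of dimension $r$. It is \emph{constant} if it has a system $\sigma(Y)=AY$ with $A\in\GL_r(k)$. It is \emph{integrable} if it carries an additive map $\theta$ that satisfies the Leibniz rule and $\theta\sigma=\lambda\sigma\theta$. For a system of $M$, integrability means that there is $B\in\gl_r(K)$ with
\begin{equation}\label{int}
\lambda\sigma(B)A=AB+\theta(A).
\end{equation}
\end{defn}

\begin{prop}\label{descent}
Let $k'$ be a $\sigma$-field extension of $k$. If $M$ becomes trivial over $k'(t^\Lambda)$, then $M$ is integrable over $K$.
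\end{prop}

\begin{proof}
Let $Z$ be a fundamental matrix over $k'(t^\Lambda)$. The matrix $B=\theta(Z)Z^{-1}$ satisfies \eqref{int}, so it suffices to show that its entries lie in $K$. Fix a total order on $\Lambda$, and normalize fractions in lowest terms so that the denominator has lowest term $1$. The coefficients of the entries of $Z$ generate over $k$ the smallest field $k_0\supset k$ such that $Z$ is defined over $k_0(t^\Lambda)$. The corresponding field for $\sigma(Z)=AZ$ is both $\sigma(k_0)$ and $k_0$. We may therefore assume that $k'=k_0$ is finitely generated over $k$.

The ring $k'\otimes_kk'$ is reduced, and $\sigma$ permutes its finitely many minimal primes. The residue field $k''$ at any one of them is a $\sigma^N$-field for some $N$, with two embeddings $\iota_1,\iota_2$ of $k'$. The matrix $\iota_1(Z)^{-1}\iota_2(Z)$ is fixed by $\sigma^N$, so its entries lie in $k''$ by Lemma~\ref{support}. It is then killed by $\theta$, whence $\iota_1(B)=\iota_2(B)$. As this holds at every minimal prime, each coefficient $b$ of an entry of $B$ satisfies $b\otimes1=1\otimes b$. Thus $b\in k$.
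\end{proof}

\section{Integrable systems}\label{int-sec}

In this section we show that an integrable module $M$ is constant. We may assume that $\Lambda\neq0$. By the cyclic vector lemma \cite[II.1.3]{Del70}, $M$ has a basis $e_i=\theta^ie$, $0\leq i<r$, and we write
\[
\theta^re=b_0e_0+\dots+b_{r-1}e_{r-1}.
\]
Since $\lambda$ is an algebraic integer, there is a lattice $\Lambda_0\subset\Lambda$ with $\lambda\Lambda_0\subset\Lambda_0$ such that the $b_i$ and the matrix of $\sigma$ are defined over the fraction field $K_0$ of $\cO=k[t^{\Lambda_0}]$. Let $M_0=\bigoplus K_0e_i$.

We first remove the singularities of $\theta$ on the torus $\operatorname{Spec}\cO$. As in \cite{SS19}, the reason this is possible is that a true singularity would be propagated by $\sigma$.

\begin{lem}\label{finite}
There are a nonzero $P\in\cO$ and a $\theta$-stable $\cO$-module $\mathcal E$ with
\[
P\bigoplus\cO e_i\subset\mathcal E\subset P^{-1}\bigoplus\cO e_i.
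\]
\end{lem}

\begin{proof}
The derivation $\theta$ acts on the monomials $t^a$ with distinct eigenvalues, so a nonzero $\theta$-stable ideal of $\cO$ contains a unit. Hence $\theta(\pi)\notin\fp$ for each prime $\fp=(\pi)$ of height one. By a \emph{stable lattice at $\fp$} we mean a finitely generated $\theta$-stable $\cO_\fp$-module that spans $M_0$.

There is at most one stable lattice at $\fp$. Indeed, let $\mathcal L$ and $\mathcal L'$ be two of them, and suppose that $\pi^j\mathcal L\subset\mathcal L'$ with $j\geq1$. For $x\in\mathcal L$ we have
\[
j\pi^{j-1}\theta(\pi)x=\theta(\pi^jx)-\pi^j\theta(x)\in\mathcal L'.
\]
So $\pi^{j-1}\mathcal L\subset\mathcal L'$. By induction $\mathcal L\subset\mathcal L'$, and by symmetry they are equal.

Let $\Sigma$ be the set of primes of height one with no stable lattice. It is finite, because $\bigoplus\cO_\fp e_i$ is stable when no $b_i$ has a pole at $\fp$. The ring $\cO$ is finite over $\sigma(\cO)$, so for each prime $\fq$ of height one, $\fp=\{y\in\cO\mid\sigma(y)\in\fq\}=(\pi)$ also has height one. Since $\theta(\sigma\pi)=\lambda\sigma(\theta\pi)\notin\fq$, the element $\sigma(\pi)$ has order one at $\fq$. If $\mathcal L$ is a stable lattice at $\fp$, then $\cO_\fq\,\sigma(\mathcal L)$ is one at $\fq$. If $\mathcal L'$ is a stable lattice at $\fq$, then $\{x\in M_0\mid\sigma(x)\in\mathcal L'\}$ is one at $\fp$. In both cases stability follows from $\theta\sigma=\lambda\sigma\theta$, and the lattice property from the fact that the $\sigma(e_i)$ form a basis of $M_0$. Therefore $\fq\in\Sigma$ if and only if $\fp\in\Sigma$.

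Let $D$ be the product of generators of the primes in $\Sigma$. We have shown that $\sigma(D)$ and $D$ have the same divisor. Multiplication by $\lambda$ has no nonzero periodic vector, so $D$ is a monomial by Lemma~\ref{support}. Hence $\Sigma$ is empty. We take for $\mathcal E$ the intersection of all the stable lattices, almost all of which equal $\bigoplus\cO_\fp e_i$.
\end{proof}

We now turn to the behavior at infinity. Each $\Q$-linear form $w:\Lambda\to\R$ defines a valuation $\nu_w$ on $K$, whose value on an element of $k[t^\Lambda]$ is the minimum of $w$ on its support. We have $\nu_w(\theta y)\geq\nu_w(y)$ and $\nu_w(\sigma y)=\nu_{w\lambda}(y)$, where $(w\lambda)(a)=w(\lambda a)$.

\begin{lem}\label{infinity}
We have $\nu_w(b_i)\geq0$ for all $i$ and all $w$.
\end{lem}

\begin{proof}
Let
\[
h(w)=\max\Bigl\{0,\ \max_i\frac{-\nu_w(b_i)}{r-i}\Bigr\}.
\]
This is the Katz rank of $M$ at $\nu_w$, and it does not depend on the cyclic vector (cf.\ \cite[\S11]{Kat70}). We recall why. Define $\nu(\sum y_ie_i)=\min_i(\nu_w(y_i)-ih(w))$. Then $\nu(\theta x)\geq\nu(x)-h(w)$ for all $x\in M$. If $h(w)>0$, then $\theta$ induces on the associated graded module a map that is linear over the graded ring of $K$. It is given by a companion matrix with a nonzero last column, so it is not nilpotent. Hence $h(w)$ is the maximum of $0$ and the numbers $\limsup_j(-\nu(\theta^jx)/j)$ for $x\in M$. Changing the basis and its weights alters $\nu$ by a bounded amount, so this description is intrinsic.

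The vector $\sigma(e)$ is also cyclic, with coefficients $\lambda^{r-i}\sigma(b_i)$. It follows that $h(w)=h(w\lambda)$. The function $h$ is continuous and piecewise linear. Let $\Pi$ be the finite set of those $a\in\Lambda$ such that $h(w)=w(a)$ on some nonempty open set of forms $w$. The identity $h(w)=h(w\lambda)$ gives $\lambda\Pi\subset\Pi$. As $\lambda$ is not a root of unity, $\Pi=\{0\}$, and so $h=0$.
\end{proof}

The following theorem is our substitute for \cite{SS19}. When $k=\C$ and $\Lambda=\Q$, it recovers the reduction of integrable Mahler systems to constant ones that is used in \cite{AS17}.

\begin{thm}\label{rigid}
Every integrable $\sigma$-module over $K$ is constant.
\end{thm}

\begin{proof}
Let $M^{\rm fin}$ be the set of $x\in M$ such that $k[\theta]x$ has finite dimension over $k$. Let $x\in\mathcal E$. By Lemma~\ref{finite}, the coordinates of $P\theta^jx$ lie in $\cO$ for all $j$. By Lemma~\ref{infinity}, for each $w$ their valuations $\nu_w$ are bounded below independently of $j$. Taking for $w$ the coordinate forms of $\Lambda_0$ and their negatives, we see that only finitely many exponents occur. So $\mathcal E\subset M^{\rm fin}$, and $M^{\rm fin}$ spans $M$ over $K$.

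For $\mu\in k$, let $M^\mu$ be the sum of the primary components of the $k[\theta]$-module $M^{\rm fin}$ that belong to irreducible polynomials whose roots have arithmetic mean $\mu$. The relations $\theta t^a=t^a(\theta+a)$ and $\theta\sigma=\lambda\sigma\theta$ give
\[
M^{\rm fin}=\bigoplus_{\mu\in k}M^\mu,\qquad t^aM^\mu=M^{\mu+a},\qquad\sigma(M^\mu)=M^{\tau(\mu)},
\]
where $\tau(\mu)=\lambda\sigma(\mu)$. Let $\mathcal R$ be a set of representatives for the classes $\mu+\Lambda$ with $M^\mu\neq0$. A $k$-basis of $\bigoplus_{\mu\in\mathcal R}M^\mu$ is then a basis of $M^{\rm fin}$ over $k[t^\Lambda]$, and hence a basis of $M$ over $K$. In particular there are only finitely many such classes, and $\tau$ permutes them.

Choose $N$ so that $\tau^N$ preserves each class. On $\Lambda$ the map $\tau^N-1$ is multiplication by $\lambda^N-1$, which is bijective. So each class contains exactly one element fixed by $\tau^N$. If $\mathcal R$ consists of these elements, then $\tau(\mathcal R)=\mathcal R$, and $\bigoplus_{\mu\in\mathcal R}M^\mu$ is stable under $\sigma$.
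\end{proof}

\section{Differentially algebraic systems}\label{alg-sec}

An element $y$ is \emph{$\theta$-algebraic} if $y,\theta y,\theta^2y,\dots$ are algebraically dependent over $K$. In this section we extend Theorem~\ref{rigid} to modules that have $\theta$-algebraic solutions. For the first two results we assume that
\begin{equation}\label{big}
C=k^\sigma\text{ is algebraically closed, and }\sigma(u)=\lambda u\text{ for some }u\in k^\times.
\end{equation}
The derivation $\delta=u\theta$ then commutes with $\sigma$. A module is integrable exactly when it carries an extension of $\delta$ that satisfies the Leibniz rule and commutes with $\sigma$.

The last case in the proof below is an infinitesimal form of the use of Cassidy's theorem in \cite[\S5]{AS17}. Derivations of this kind on algebraic groups are studied in \cite{Bui92}.

\begin{lem}\label{quotient}
Assume \eqref{big}. Let $S\neq K$ be a Picard-Vessiot ring over $K$, and suppose that $\delta$ extends to a derivation of $S$ commuting with $\sigma$. Then $S$ contains an integrable $\sigma$-module that is not contained in $K$.
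\end{lem}

\begin{proof}
Let $G$ be the Galois group. If $G$ is not connected, take the finite \'etale $K$-algebra $S^{G^0}$. Each of its elements $s$ is a root of a separable polynomial over $K$, so $\delta(s)\in K[s]$.

Now let $G$ be connected, and let $X=\{x\in S\mid\sigma(x)-x\in K\}$. This space is stable under $\delta$. Sending $x$ to the map $g\mapsto g(x)-x$ identifies $X/K$ with $\operatorname{Hom}(G,\mathbb G_a)$, which has finite dimension over $C$. If $X\neq K$, take the $K$-span of $X$. Next suppose that $X=K$ and that $G$ has a nontrivial character. Then there is a unit $y\in S\setminus K$ with $\sigma(y)/y\in K$. We have $\delta(y)/y\in X=K$, so we may take $Ky$.

In the remaining case $G$ has no quotient $\mathbb G_a$ or $\mathbb G_m$, so it differs from its radical $R$. The Lie algebra $\fg$ of $G$ consists of the $K$-linear derivations of $S$ that commute with $\sigma$. Therefore $[\delta,\cdot\,]$ is a $C$-linear derivation of $\fg$. It preserves the radical $\fr$, so $\delta$ preserves $S^R=\{s\in S\mid\fr s=0\}$. On the semisimple algebra $\fg/\fr$ it is inner, say equal to $[\xi,\cdot\,]$ with $\xi\in\fg$. On $S^R$ the derivation $\delta-\xi$ thus commutes with $\fg$, and hence with $G$. It also commutes with $\sigma$ and agrees with $\delta$ on $K$. We take the isotypic component of $S^R$ of any nontrivial irreducible representation of $G/R$. It is nonzero and finite-dimensional over $K$, and it is stable under $\sigma$ and $\delta-\xi$.
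\end{proof}

Given a system $\sigma(Y)=AY$, let $G_d$ be the Galois group of its \emph{$d$-th prolongation}, the system satisfied by $(Y,\delta Y,\dots,\delta^dY)$.

\begin{prop}\label{trivialize}
Assume \eqref{big}, and suppose that $\dim G_d$ is bounded. Then there are $N\geq1$ and a $\sigma^N$-field extension $k'$ of $k$ such that the system becomes trivial over $k'(t^\Lambda)$.
\end{prop}

\begin{proof}
By Wibmer's construction \cite[Thm.~8 and its proof]{Wib12}, there is a $K$-algebra $S$ with commuting extensions of $\sigma$ and $\delta$, and with a fundamental matrix $Z$, such that $S$ is the union of the rings
\[
S_d=K[Z,\delta Z,\dots,\delta^dZ,\tfrac1{\det Z}]
\]
and each $S_d$ is a Picard-Vessiot ring for the $d$-th prolongation. An element of the kernel of the surjection $G_{d+1}\to G_d$ adds to $\delta^{d+1}Z$ a matrix $Zc$ with $c\in\gl_r(C)$. So this kernel is a vector group. Since the dimensions are bounded, the kernel is trivial for large $d$, and then $S=S_d$. Let $G$ be the Galois group of $S$.

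We argue by induction on the dimension and then on the number of components of $G$. If $G$ is trivial, then $S=K$ and we are done. Otherwise Lemma~\ref{quotient} gives an integrable module $M'\subset S$ that is not contained in $K$. It is nontrivial because $S^\sigma=C$. By Theorem~\ref{rigid}, $M'$ has a system with coefficients in $k$. By (G2), this system becomes trivial over a $\sigma^N$-field extension $k'$ of $k$ with constants $C$.

Now replace $(k,\sigma)$ by $(k',\sigma^N)$. Condition \eqref{big} still holds. By (G3), each $G_d$ is replaced by a closed subgroup, and for large $d$ this subgroup lies in the kernel of the representation attached to $M'$. So $G$ is replaced by a proper closed subgroup, and the induction hypothesis applies.
\end{proof}

We no longer assume \eqref{big}.

\begin{thm}\label{core}
Suppose that every $\sigma$-periodic element of $k$ is fixed by $\sigma$. Let $F$ be a $\sigma$-field extension of $K$, with an extension of $\theta$ such that $\theta\sigma=\lambda\sigma\theta$. Let $M\subset F$ be a $\sigma$-module whose elements are $\theta$-algebraic. Then $M$ is constant as a $\sigma^N$-module for some $N\geq1$.
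\end{thm}

\begin{proof}
The hypothesis says that $k^\sigma$ is algebraically closed in $k$. So $k\otimes_{k^\sigma}\overline{k^\sigma}$ is a $\sigma$-field with algebraically closed constants. Applying (G2) to $\sigma(y)=\lambda y$ and replacing $\sigma$ by a power, we obtain an extension $k_1$ of $k$ that satisfies \eqref{big}. Let $K_1=k_1(t^\Lambda)$.

Let $f_1,\dots,f_r$ be a basis of $M$, and let $F_0$ be the field generated over $K$ by all the $\theta^jf_i$. It is stable under $\sigma^{\pm1}$ and $\theta$. It is finitely generated, because the $f_i$ are $\theta$-algebraic. The ring
\[
K_1\otimes_KF_0\otimes_K\dots\otimes_KF_0\qquad(r\text{ copies of }F_0)
\]
is reduced and Noetherian. Its minimal primes are stable under $\theta$ and permuted by $\sigma$. Let $Z$ be the matrix whose $(i,j)$ entry is $f_i$ in the $j$-th copy of $F_0$. As the $f_i$ are linearly independent over $K$, we have $\det Z\neq0$. So some minimal prime does not contain $\det Z$. The residue field at this prime carries $\theta$ and a power of $\sigma$, has finite transcendence degree over $K_1$, and contains fundamental matrices for all the prolongations. By (G4), their Galois groups over $K_1$ have bounded dimension.

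By Proposition~\ref{trivialize}, $M$ becomes trivial over $k'(t^\Lambda)$ for some $\sigma^N$-field extension $k'$ of $k$. Proposition~\ref{descent} shows that the $\sigma^N$-module $M$ is integrable over $K$, and Theorem~\ref{rigid} that it is constant.
\end{proof}

\section{Hypertranscendence}\label{hyper-sec}

We return to a nonsingular matrix $T$ with nonnegative integer entries. Exponents $m$ are rows, so that $\sigma(z^m)=z^{mT}$. For a column $v\in\C^n$ let $\theta_v=\sum v_iz_i\,\partial/\partial z_i$. Then
\begin{equation}\label{commute}
\theta_v(z^m)=(m\cdot v)z^m\qquad\text{and}\qquad\theta_v\sigma=\sigma\theta_{Tv}.
\end{equation}
The monoids $\Gamma_j=\frac1{j!}\N^nT^{-j}$ are isomorphic to $\N^n$ and form an increasing sequence. Let $F$ be the union of the fraction fields of the rings $\C[[z^{\Gamma_j}]]$, and let $K=\C(z^{\Q^n})\subset F$. Both fields carry the derivations $\theta_v$, and $\sigma$ is an automorphism of both.

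We call $f\in F$ a \emph{Mahler element} if it lies in a $\sigma$-module $M\subset F$ over $K$. Every solution of \eqref{mahler} is a Mahler element. An element $y$ is $\theta_v$-algebraic exactly when $\C(y,\theta_vy,\dots)$ has finite transcendence degree, so this notion is the same over every subfield of $K$ containing $\C$.

\begin{lem}\label{eigen}
Let $y\in F$ and $v\in\C^n$.
\begin{enumerate}
\item If $y\neq0$ and $\sigma^N(y)=cy$ with $c\in\C$ and $N\geq1$, then $c$ is a root of unity.
\item If $\theta_v^2y=0$, then $\theta_vy=0$.
\item If $\theta_vy=0$ and the coordinates of $v$ are linearly independent over $\Q$, then $y\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
In the basis of $\Gamma_j$ the operator $\sigma$ again has matrix $T$. So we may assume that $y=g_1/g_2$ with $g_1,g_2\in\C[[z]]$. Let $w\in\R_{>0}^n$ have $\Q$-linearly independent coordinates. Ordering exponents by $m\cdot w$, we can expand $y$ as a Hahn series. The derivation $\theta_v$ acts term by term, which gives (2) and (3).

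Let $\ell_w(y)$ be the leading coefficient of this series. The leading exponent of $g_i$ is a minimal element of its support for the coordinatewise order, and there are finitely many of these by Dickson's lemma. So $\ell_w(y)$ takes finitely many values as $w$ varies. Since $\ell_w(\sigma y)=\ell_{Tw}(y)$, we have $c^j\ell_w(y)=\ell_{T^{Nj}w}(y)$ for all $j\geq0$. This gives (1).
\end{proof}

Theorem~\ref{core} concerns eigendirections only. The next lemma lets us reduce to them.

\begin{lem}\label{finitely}
Let $M\subset F$ be a finite-dimensional $K$-subspace, and let $M_v$ be the subspace of its $\theta_v$-algebraic elements.
\begin{enumerate}
\item For each $y\in M$, the set of $v$ with $y\in M_v$ is a linear subspace of $\C^n$.
\item Only finitely many subspaces $M_v$ occur as $v$ ranges over $\C^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be the field generated over $K$ by $M$ and all its derivatives. Let $\mathcal D$ be the ring of linear differential operators in the $\theta_v$ with coefficients in $L$. It is left Noetherian. The module of K\"ahler differentials $\Omega=\Omega_{L/K}$ is a finitely generated $\mathcal D$-module, with $\theta_v\,dy=d(\theta_vy)$; see \cite{Joh69}.

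Call an element $\omega$ of a $\mathcal D$-module \emph{$v$-torsion} if $L[\theta_v]\omega$ has finite dimension over $L$. Then $y$ is $\theta_v$-algebraic if and only if $dy$ is $v$-torsion. If $W$ is a finite-dimensional $\theta_v$-stable $L$-subspace, then so is $W+\theta_{v'}W$ for every $v'$. Hence the $v$-torsion elements form a submodule.

For a $\mathcal D$-module $U$, let $V(U)$ be the set of $v$ such that all of $U$ is $v$-torsion. If $v,v'\in V(U)$ and $\omega\in U$, then $L[\theta_v,\theta_{v'}]\omega$ is finite-dimensional. So $V(U)$ is a linear subspace. Taking $U=\mathcal D\,dy$ gives (1).

Any nonzero module has a nonzero submodule $U$ for which $\dim V(U)$ is maximal. Such a $U$ has no nonzero $v$-torsion element unless $v\in V(U)$. By Noetherianity, $\Omega$ has a finite filtration whose quotients $U_1,\dots,U_s$ all have this last property. Suppose that $v$ and $v'$ belong to exactly the same subspaces $V(U_i)$. Intersect the filtration with the $v$-torsion submodule of $\Omega$. The $i$-th quotient is zero unless $v\in V(U_i)$, and in that case it is $v'$-torsion. An extension of $v'$-torsion modules is $v'$-torsion. So $M_v\subset M_{v'}$, and by symmetry $M_v=M_{v'}$. This proves (2).
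\end{proof}

Let $E\subset\C^n$ be the sum of the generalized eigenspaces of $T$ for the eigenvalues that are not roots of unity.

\begin{thm}\label{direction}
Let $f\in F$ be a Mahler element and let $v\in E$. The following are equivalent.
\begin{enumerate}
\item The element $f$ is $\theta_v$-algebraic.
\item The element $f$ is a $K$-linear combination of elements of $F$ killed by $\theta_v$.
\end{enumerate}
If $f\in\C[[z]]$, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item There is a nonzero $Q\in\C[z]$ such that $m\cdot v$ takes finitely many values on the support of $Qf$.
\end{enumerate}
If $v\neq0$ and every power of $T$ has irreducible characteristic polynomial over $\Q$, then {\rm(1)} implies that $f\in K$.
\end{thm}

\begin{proof}
Assume (1), and let $M\subset F$ be a $\sigma$-module containing $f$. By \eqref{commute} we have $M_{T^jv}=\sigma^{-j}(M_v)$. By Lemma~\ref{finitely}(2) this sequence is periodic. After replacing $T$ by a power, we may assume that it is constant, and that no root of unity other than $1$ is an eigenvalue of $T$. Let $V\subset E$ be the span of the $T^jv$. Then $M_v$ is a $\sigma$-module, and by Lemma~\ref{finitely}(1) its elements are $\theta_{v'}$-algebraic for all $v'\in V$.

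Choose a complete flag $0=V_0\subset\dots\subset V_s=V$ of $T$-stable subspaces. Let
\[
F_i=\{y\in F\mid\theta_{v'}y=0\text{ for all }v'\in V_i\},\qquad K_i=\C(z^{\Xi_i}),
\]
where $\Xi_i=\{m\in\Q^n\mid m\cdot V_i=0\}$. These are $\sigma$-fields, with $K_i\subset F_i$. We claim that for each $i$, the space $M_v$ has a $K$-basis in $F_i$ whose $K_i$-span $M^{(i)}$ is stable under a power of $\sigma$. This is clear for $i=0$. Assume it for some $i<s$, and replace $\sigma$ by that power.

Choose $v'\in V_{i+1}\setminus V_i$ and let $\theta=\theta_{v'}$. We have $Tv'\equiv\lambda v'\pmod{V_i}$ for an eigenvalue $\lambda$ of $T$ that is not a root of unity. So $\theta\sigma=\lambda\sigma\theta$ on $F_i$. The map $m\mapsto m\cdot v'$ sends $\Xi_i$ onto a subspace $\Lambda\subset\C$, with kernel $\Xi_{i+1}$. A $\Q$-linear section of this map identifies $K_i$ with the field $k(t^\Lambda)$ of \eqref{setting}, where $k=K_{i+1}$. By Lemma~\ref{support}, the periodic elements of $k$ are fixed. Theorem~\ref{core} therefore gives a basis of $M^{(i)}$, written as a column $g$, such that $\sigma^N(g)=Ag$ with $A$ defined over $K_{i+1}$.

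It remains to show that $\theta g=0$. Since $\theta A=0$, we have $\sigma^N(\theta^jg)=\lambda^{-Nj}A\theta^jg$ for all $j$. Let $j$ be minimal such that
\[
\theta^jg=\sum_{l<j}y_l\,\theta^lg\qquad\text{with }y_l\in F.
\]
The $y_l$ are unique. Applying $\sigma^N$ gives $\sigma^N(y_l)=\lambda^{-N(j-l)}y_l$, so $y_l=0$ by Lemma~\ref{eigen}(1). Thus $\theta^jg=0$, and $\theta g=0$ by Lemma~\ref{eigen}(2). This proves the claim.

The case $i=s$ gives (2). Suppose that $v\neq0$ and that all powers of $T$ have irreducible characteristic polynomial. Then $V$ contains an eigenvector. The rational rows orthogonal to it form a proper $T$-stable subspace, which must be zero. So $F_s=\C$ by Lemma~\ref{eigen}(3), and $f\in K$.

Clearly (2) implies (1). Now let $f\in\C[[z]]$, and assume (2). Every nonzero element of $\C[z^{\Q^n}]$ divides a nonzero element of $\C[z]$. So for some nonzero $Q\in\C[z]$ we have a finite sum $Qf=\sum z^{m_l}g_l$ with $\theta_vg_l=0$. Then $Qf$ is killed by $\prod_l(\theta_v-m_l\cdot v)$, which gives (3). Conversely, (3) says that a nonzero polynomial in $\theta_v$ kills $Qf$, and this implies (1).
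\end{proof}

For example, suppose that no eigenvalue of $T$ is a root of unity. Then a $T$-Mahler function satisfies an algebraic differential equation in $z_i$ if and only if some nonzero polynomial multiple of it has bounded degree in $z_i$. Our main result allows such eigenvalues.

\begin{thm}\label{dichotomy}
Suppose that no variable $z_i$ is $\sigma$-periodic, and let $f\in\C[[z]]$ be a $T$-Mahler function. Then either $f\in\C(z)$, or there is an index $i$ such that the derivatives $\partial^jf/\partial z_i^j$, $j\geq0$, are algebraically independent over $\C(z)$.
\end{thm}

\begin{proof}
We first observe, as in \cite[\S2]{Bre26}, that each row of $T^n$ has sum at least $2$. Otherwise $z_i,\sigma(z_i),\dots,\sigma^n(z_i)$ would all be variables for some $i$, and one of them would be periodic. So $mT^j$ grows at least exponentially for every nonzero $m\in\R_{\geq0}^n$. On the other hand, if $m\cdot E=0$, then $mT^j$ grows at most polynomially. Hence the linear map $m\mapsto(m\cdot v)_v$, where $v$ runs through a basis of $E$, vanishes nowhere on $\R_{\geq0}^n\setminus\{0\}$. Its fibers in $\N^n$ are therefore finite.

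Suppose that there is no index $i$ as in the statement. By Lemma~\ref{finitely}(1), $f$ is $\theta_v$-algebraic for every $v$. Let $Q$ be the product of the polynomials given by Theorem~\ref{direction}(3) for our basis of $E$. The support of $Qf$ meets only finitely many fibers of the map above, so $Qf$ is a polynomial.
\end{proof}

If $z_i$ is periodic, then $\exp(z_i)$ is a $T$-Mahler function, so the hypothesis is necessary. For $n=1$, Theorem~\ref{dichotomy} is the Mahler case of the main theorem of \cite{ADH21}. For general $n$ it contains \cite[Thm.~1.6]{Bre26}, because an algebraic function is differentially algebraic in every variable.

\section{Partial differential equations}\label{pde-sec}

Call $y$ \emph{$\Delta$-algebraic} if its partial derivatives of all orders are algebraically dependent over $K$. Such elements form a differential field. Finitely many of them, together with their derivatives of order at most $d$, generate a field of transcendence degree $O(d^{n-1})$ over $K$ \cite[Ch.~II]{Kol73}.

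Until Theorem~\ref{pde} we assume that $T\neq(1)$ and that every power of $T$ has irreducible characteristic polynomial. The eigenvalues $\lambda_1,\dots,\lambda_n$ are then distinct, and none is a root of unity. Let $v_i$ be corresponding eigenvectors, and put $\theta_i=\theta_{v_i}$. The coordinates of $v_i$ are linearly independent over $\Q$. So for each $i$, the triple $(K,\sigma,\theta_i)$ is of the form \eqref{setting} with $k=\C$. By Theorem~\ref{rigid}, a module that is integrable for a single $\theta_i$ has a system with coefficients in $\C$. Its Galois group is then abelian \cite[Lem.~2.1]{AS17}. We also have
\begin{equation}\label{noeigen}
y\in F,\quad c\in\C,\quad\sigma(y)=cy\quad\Longrightarrow\quad y\in\C.
\end{equation}
Indeed, if $y\neq0$, then $\sigma$ multiplies $\theta_1(y)/y$ by $\lambda_1^{-1}$, and parts (1) and (3) of Lemma~\ref{eigen} apply.

Let $f\in F$ be a $\Delta$-algebraic Mahler element. Let $M$ be the $\sigma$-module generated by $1$ and $f$, with Picard-Vessiot ring $S$ and Galois group $G$. All elements of $M$ are $\Delta$-algebraic. We make two preparations, each of which may require replacing $\sigma$ by a power.

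First, we may assume that $G$ is connected. The derivation $\theta_1$ extends uniquely to the \'etale algebra $S^{G^0}$, which is therefore integrable, and hence constant. Its Galois group is finite. So it is a direct sum of modules $\sigma(y)=cy$, and each $c$ is a root of unity by \eqref{noeigen}. It becomes trivial for a power of $\sigma$, and for this power the Galois group of $M$ is $G^0$.

Second, we may assume that the group generated by the $\lambda_i$ is torsion-free. Let $\bigoplus_\mu Ku_\mu$ be its group algebra over $K$, with $\sigma(u_\mu)=\mu u_\mu$ and $\theta_i(u_\mu)=0$. By \eqref{noeigen} this is a Picard-Vessiot ring, whose Galois group is a torus. Let $K'$ be its fraction field, and put $u_i=u_{\lambda_i}$.

Let $F_0\subset F$ be the field generated by $M$ and all its derivatives. It is a union of finitely generated $\sigma$-field extensions of $K$. In each of them the algebraic closure of $K$ is a $\sigma$-module, and so equals $K$ by Theorem~\ref{direction}. Thus $F_0$ is a regular extension of $K$, and we can form the fraction field $L$ of
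\[
K'\otimes_KF_0\otimes_K\dots\otimes_KF_0\qquad(\dim M\text{ copies of }F_0).
\]
All elements of $L$ are $\Delta$-algebraic. As in the proof of Theorem~\ref{core}, $M$ becomes trivial over $L$. So does every module obtained from $M$ by constructions of linear algebra.

\begin{prop}\label{solvable}
If a Mahler element $f$ is $\Delta$-algebraic, then the Galois group of the $\sigma$-module it generates has solvable identity component.
\end{prop}

\begin{proof}
Suppose that the connected group $G$ has a simple adjoint quotient $H$, with Lie algebra $\fh$. Let $\sigma(Y)=AY$ be a system whose solution space is the adjoint representation of $H$, and let $Z$ be a fundamental matrix in $L$. The Galois group of this system over $K'$ is a normal subgroup of $H$ with abelian quotient, so it is still $H$.

The derivations $\delta_i=u_i\theta_i$ commute with $\sigma$ and with each other. Let $\C_d=\C[\varepsilon_1,\dots,\varepsilon_n]/(\varepsilon_1,\dots,\varepsilon_n)^{d+1}$, and consider the ring homomorphism
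\[
J_d=\sum_{|\alpha|\leq d}\frac{\varepsilon^\alpha\delta^\alpha}{\alpha!}:L\to L\otimes\C_d.
\]
We regard $\sigma(Y)=J_d(A)Y$ as a system over $K'$. Its solution space is a free $\C_d$-module, on which its Galois group $H_d$ acts $\C_d$-linearly. Since $J_d(Z)$ gives a full set of solutions, (G4) shows that $\dim H_d=O(d^{n-1})$.

The bracket of $\fh$ comes from a bilinear map defined over $K$. Applying $J_d$ to this map makes the solution space a Lie algebra over $\C_d$, on which $H_d$ acts by automorphisms. Every derivation of $\fh$ is inner. So the kernel $U_d$ of the surjection $H_d\to H_{d-1}$ is an $H$-stable subspace of $\bigoplus_{|\alpha|=d}\varepsilon^\alpha\fh$.

We claim that $U_1=\bigoplus_i\varepsilon_i\fh$. If not, Schur's lemma gives a nonzero $(c_i)\in\C^n$ such that $\sum c_i\xi_i=0$ whenever $\sum\varepsilon_i\xi_i\in U_1$. The first prolongation with respect to $\delta=\sum c_i\delta_i$ is obtained by substituting $c_i\varepsilon$ for $\varepsilon_i$, so its Galois group is $H$. As $H$ is reductive, this prolongation splits. That is, there is a matrix $B$ over $K'$ with
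\[
\sigma(B)A=AB+\sum_ic_iu_i\theta_i(A).
\]
The entries of $B$ and the $u_i$ span a $\sigma$-module over $K$. Its denominators form a nonzero $\sigma$-ideal in the $\sigma$-simple ring $\bigoplus Ku_\mu$, so $B$ has entries in this ring. If $B_i$ is the coefficient of $u_i$ in $B$, then
\[
\lambda_i\sigma(B_i)A=AB_i+c_i\theta_i(A).
\]
Choosing $i$ with $c_i\neq0$, we find that the system is integrable for $\theta_i$. Then $H$ is abelian, which is absurd. This proves the claim.

Lift $\varepsilon^\beta\xi\in U_{d-1}$ and $\varepsilon_i\xi'\in U_1$ to $H_d$. The commutator of the lifts is $\varepsilon^\beta\varepsilon_i[\xi,\xi']\in U_d$. Since $[\fh,\fh]=\fh$, it follows by induction that $U_d=\bigoplus_{|\alpha|=d}\varepsilon^\alpha\fh$ for all $d$. So $\dim H_d\geq\binom{n+d}n$, a contradiction.
\end{proof}

We are left with equations of order one. Suppose that $x\in L$ satisfies $\sigma(x)=cx+b$ with $c\in\C^\times$ and $b\in K$. For $\alpha\in\N^n$, the derivative $\theta^\alpha x$ satisfies the same kind of equation, with
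\[
c_\alpha=c\lambda^{-\alpha}\qquad\text{and}\qquad b_\alpha=\lambda^{-\alpha}\theta^\alpha(b).
\]
Let $M_\alpha$ be the module with basis $1,x_\alpha$ such that $\sigma(x_\alpha)=c_\alpha x_\alpha+b_\alpha$. We say that it \emph{splits} if the submodule $K$ has a complement, that is, if $b_\alpha=\sigma(g)-c_\alpha g$ for some $g\in K$. The next lemma is a Galois-theoretic form of the criteria of \cite{Kub77} and \cite{LvdP77}.

\begin{lem}\label{split}
If the $\lambda_i$ are multiplicatively independent, then some $M_\alpha$ splits.
\end{lem}

\begin{proof}
Adjoin to $L$ an indeterminate $y_0$ with $\sigma(y_0)=cy_0$. The elements $\theta^\alpha x$ and $y_0u^{-\alpha}$ give a fundamental matrix for $\bigoplus_{|\alpha|\leq d}M_\alpha$. By (G4), its Galois group has dimension $O(d^{n-1})$.

This group is an extension of a diagonalizable group by a subspace $U\subset\bigoplus_{|\alpha|\leq d}\C$. The diagonalizable group acts on the coordinate of index $\alpha$ through the character attached to $c_\alpha$. The $c_\alpha$ are distinct, so these characters are distinct by \eqref{noeigen}. Hence $U$ is a sum of coordinate lines. For large $d$ some line is missing. The corresponding $M_\alpha$ has a diagonalizable Galois group, so it splits.
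\end{proof}

We now drop the assumption of irreducibility.

\begin{thm}\label{pde}
Suppose that no variable is $\sigma$-periodic. The following are equivalent.
\begin{enumerate}
\item The characteristic polynomial of $T$ is irreducible over $\Q$, and its roots are multiplicatively independent.
\item For every irrational $T$-Mahler function $f\in\C[[z]]$, the partial derivatives of $f$ of all orders are algebraically independent over $\C(z)$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). For every $N$, the $\lambda_i^N$ are distinct and conjugate over $\Q$, so the discussion above applies. Let $f$ be $\Delta$-algebraic, and suppose that $M\neq K$. By Proposition~\ref{solvable} and the Lie--Kolchin theorem, there is $x\in M\setminus K$ with $\sigma(x)=ax+b$, where $a\in K^\times$ and $b\in K$.

We first show that we may take $a\in\C$. There is a nonzero $y\in L$ with $\sigma(y)=ay$. The element $h=\theta_1(y)/y$ satisfies
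\[
\sigma(h)=\lambda_1^{-1}h+\lambda_1^{-1}\theta_1(a)/a.
\]
Consider the modules $M_\alpha$ attached to this equation. Here $c_\alpha\neq1$ for all $\alpha$, and by Lemma~\ref{split} some $M_\alpha$ splits. Let $\beta$ be obtained from $\alpha$ by adding $1$ to its $i$-th entry, and suppose that $M_\beta$ splits, say $b_\beta=\sigma(g)-c_\beta g$. Then
\[
\lambda_i\sigma(g)=c_\alpha g+\theta_i(b_\alpha),
\]
so setting $\theta_i(x_\alpha)=g$ makes $M_\alpha$ integrable for $\theta_i$. Thus $M_\alpha$ has a system with coefficients in $\C$. Comparing composition factors and using \eqref{noeigen}, we see that its matrix has the distinct eigenvalues $1$ and $c_\alpha$. So $M_\alpha$ splits. By descending induction $M_0$ splits, that is,
\[
\lambda_1\sigma(g)a=ag+\theta_1(a)\qquad\text{for some }g\in K.
\]
This is \eqref{int} for the equation $\sigma(y)=ay$, which is therefore constant. After multiplying $x$ by an element of $K^\times$, we may assume that $a=c\in\C^\times$.

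Now apply Lemma~\ref{split} to $x\in F_0$. For some $\alpha$ and some $g\in K$, the element $\theta^\alpha x-g\in F$ satisfies $\sigma(y)=c_\alpha y$. So $\theta^\alpha x\in K$ by \eqref{noeigen}. Every derivative of $x$ is a Mahler element. By Theorem~\ref{direction}, a Mahler element $y$ with $\theta_i(y)\in K$ lies in $K$. Descending induction gives $x\in K$, a contradiction. Hence $f\in K\cap\C[[z]]$, and $f$ is rational.

Now suppose that (1) fails. For nonzero $m\in\N^n$, let $f_m=\sum_{j\geq0}z^{mT^j}$. It satisfies $f_m=z^m+\sigma(f_m)$, so it is a $T$-Mahler function. It is irrational, because the total degrees of its terms have unbounded gaps. If a nonzero polynomial $P$ vanishes at all the $mT^j$, then
\[
P(z_1\partial/\partial z_1,\dots,z_n\partial/\partial z_n)f_m=0.
\]
So it suffices to find an orbit that lies on a hypersurface.

If the matrix $T$ is reducible, it preserves a proper coordinate subspace, and we take $m$ in that subspace. Suppose that the matrix is irreducible but its characteristic polynomial is reducible. By the Perron--Frobenius theorem, its spectral radius is a simple eigenvalue with a positive left eigenvector. If $p$ is the minimal polynomial of this eigenvalue, then $\{m\mid m\,p(T)=0\}$ is a proper $T$-stable rational subspace. It contains a positive vector, and hence a positive integer vector. Finally, suppose that the characteristic polynomial is irreducible and that $\prod\lambda_i^{\alpha_i}=1$ for some nonzero $\alpha\in\Z^n$. Then the nonconstant rational function $\prod(m\cdot v_i)^{\alpha_i}$ of $m$ is defined and constant on every nonzero rational orbit.
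\end{proof}

When (1) fails, we do not list all the Mahler functions that satisfy a partial differential equation. If the powers of $T$ have irreducible characteristic polynomials, Proposition~\ref{solvable} shows that they come from iterated equations of order one.

\begin{eg}
Let $T=\left(\begin{smallmatrix}3&1\\1&1\end{smallmatrix}\right)$. Its eigenvalues $2\pm\sqrt2$ have norm $2$, and their quotient is not a root of unity, so they are multiplicatively independent. The series
\[
f=\sum_I\prod_{j\in I}\sigma^j(z_1),
\]
where $I$ ranges over the finite subsets of $\N$ with no two consecutive elements, satisfies $f=\sigma(f)+z_1\sigma^2(f)$. The degrees $1,4,14,\dots$ of the $\sigma^j(z_1)$ grow by a factor of at least $3$. So the degrees of the terms of $f$ have unbounded gaps, and $f$ is irrational. By Theorem~\ref{pde}, it satisfies no algebraic partial differential equation.

In contrast, let $T=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and $f=\sum_{j\geq0}z_1^{\varphi_{j+1}}z_2^{\varphi_j}$, where the $\varphi_j$ are the Fibonacci numbers. By Theorem~\ref{direction}, $f$ is not $\theta_v$-algebraic for any $v\neq0$. Yet with $D_i=z_i\,\partial/\partial z_i$ we have $(D_1^2-D_1D_2-D_2^2)^2f=f$.
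\end{eg}

We conclude with an application to values. Suppose that no eigenvalue of $T$ is a root of unity, and that its spectral radius has a positive eigenvector. A point $\omega\in(\Qb^\times)^n$ is \emph{admissible} if its orbit under the monomial map of $T$ tends to $0$, and no monomial $z^m$ with $0\neq m\in\Z^n$ equals $1$ along an infinite arithmetic progression of this orbit.

We use the lifting theorem \cite[Thm.~1.2]{Bre26}, which refines \cite[Thm.~3.3]{AF}. Let $g\in\Qb[[z]]^r$ satisfy $g=A\sigma(g)$ with $A\in\GL_r(\Qb(z))$, and let $A$ be defined and invertible on the orbit of an admissible point $\omega$. The theorem states that every homogeneous relation over $\Qb$ among the values $g_i(\omega)$ is the specialization at $\omega$ of a homogeneous relation over $\Qb[z]$ among the $g_i$. The following corollary extends the number-theoretic application in \cite{ADH21} to several variables.

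\begin{cor}\label{values}
Let $T$ be as above, and let $f\in\Qb[[z]]$ be an irrational $T$-Mahler function. There is an index $i$ with the following property. For each $d\geq0$ there is a nonzero $R\in\Qb[z]$ such that the numbers $(\partial^jf/\partial z_i^j)(\omega)$, $0\leq j\leq d$, are algebraically independent for every admissible $\omega$ whose orbit avoids the zeros of $R$. If $T$ satisfies Theorem~\ref{pde}(1), the same holds for the family of all partial derivatives of order at most $d$.
\end{cor}

\begin{proof}
Let $g_1,\dots,g_s$ be the derivatives in question. They are algebraically independent over $\Qb(z)$ by Theorem~\ref{dichotomy} or Theorem~\ref{pde}. They are $T$-Mahler functions, so they can be completed to a vector $(1,g_1,\dots,g_r)$ of power series satisfying a system with invertible matrix $A$ \cite[\S2]{Bre26}.

Let $X\subset\mathbb A^{n+r}$ be the variety defined by the relations among $z,g_1,\dots,g_r$. Its projection to the first $n+s$ coordinates is dominant. So the image contains the set where some nonzero polynomial $D(z,y_1,\dots,y_s)$ does not vanish. Choose $R$ so that $R(\omega)\neq0$ forces $A(\omega)$ to be defined and invertible, and $D(\omega,y)$ to be a nonzero polynomial. By the lifting theorem, any relation $P(g_1(\omega),\dots,g_s(\omega))=0$ holds on the whole fiber of $X$ over $\omega$. Then $P$ vanishes wherever $D(\omega,y)\neq0$, and so $P=0$.
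\end{proof}

\end{document}
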